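\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\head}[1]{\medskip\noindent{\bf #1 }\nopagebreak}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\begin{document}

\title{Quasi-isometric classification of wreath products with infinite lamp groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and statements of results}

This paper classifies, up to quasi-isometry, the wreath products with an arbitrary infinite lamp group and a non-amenable base of finite asymptotic dimension. Apart from Lie groups, all groups below are finitely generated and carry word metrics. A product of metric spaces carries the sum of the metrics.

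The wreath product with \emph{lamp group} $A$ and \emph{base} $H$ is
\[
A\wr H=\Big(\bigoplus_H A\Big)\rtimes H .
\]
Dyubina \cite{Dy} observed that its geometry depends only on the bilipschitz classes of $A$ and $H$. The problem is to decide how much of these two classes can be recovered. For finite lamp groups this was done by Eskin, Fisher and Whyte \cite{EFW1,EFW2} over $\Z$, and by Genevois and Tessera \cite{GT} over finitely presented one-ended bases. In the latter setting, if the bases are non-amenable, the wreath products are quasi-isometric exactly when the bases are quasi-isometric and the orders of the lamp groups have the same prime divisors.

Much less is known for infinite lamp groups. Bensaid, Genevois and Tessera \cite{BGT} work under the hypothesis that neither base embeds in, or is coarsely separated by a subspace of, a power of the other lamp group. They show that the bases are then quasi-isometric, and that each lamp group embeds quasi-isometrically in a power of the other. Their hypothesis fails for free bases, including $\Z$. Dumoncel \cite{Du} obtained a classification for virtually abelian lamp groups, over bases which are virtually abelian or satisfy hypotheses of the kind used in \cite{BGT}.

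To state our main result we need one definition. A group $A$ is a \emph{factor} of a metric space $W$ if $W$ is bilipschitz equivalent to $A\times Z$ for some metric space $Z$.

\begin{theorem}\label{thm:main}
Let $A$ and $B$ be infinite groups, and let $H$ and $K$ be non-amenable groups of finite asymptotic dimension. Then $A\wr H$ and $B\wr K$ are quasi-isometric if and only if
\begin{itemize}
\item[{\rm(i)}] $H$ and $K$ are quasi-isometric, and
\item[{\rm(ii)}] for some $n$, $A$ is a factor of $B^n$ and $B$ is a factor of $A^n$.
\end{itemize}
\end{theorem}

For finite groups, (ii) says that $|A|$ and $|B|$ have the same prime divisors, so it extends the condition of \cite{GT}. Nothing is assumed about the growth of the lamp groups, about ends, or about finite presentability. The base may for example be any non-amenable free, hyperbolic, Coxeter or arithmetic group, see \cite{BD}.

For lattices in Carnot groups the criterion becomes algebraic:

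\begin{theorem}\label{thm:carnot}
Let $A$ and $B$ be lattices in non-trivial Carnot groups $G_A$ and $G_B$, and let $H$ and $K$ be as in Theorem~\ref{thm:main}. Then $A\wr H$ and $B\wr K$ are quasi-isometric if and only if $H$ and $K$ are quasi-isometric and each of the Lie groups $G_A$, $G_B$ is isomorphic to a direct factor of a power of the other.
\end{theorem}

For instance, let $\Gamma$ be the integer Heisenberg group and $F_2$ the free group of rank two. Then $(\Gamma\times\Z)\wr F_2$ is quasi-isometric to $(\Gamma\times\Z^2)\wr F_2$. It is not quasi-isometric to $\Gamma\wr F_2$, although each of $\Gamma$ and $\Gamma\times\Z$ embeds quasi-isometrically in a power of the other.

When the lamp groups are products of hyperbolic groups, we can allow amenable bases as well.

\begin{theorem}\label{thm:hyp}
Let $A=A_1\times\dots\times A_m$ and $B=B_1\times\dots\times B_n$, where $m,n\ge1$ and the $A_i$ and $B_j$ are non-elementary hyperbolic groups. Let $H$ and $K$ be infinite groups of finite asymptotic dimension. Then $A\wr H$ and $B\wr K$ are quasi-isometric if and only if there are a quasi-isometry $h:H\to K$, a constant $C$ and a bijection
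\[
\theta:H\times\{1,\dots,m\}\to K\times\{1,\dots,n\}
\]
such that, whenever $\theta(u,i)=(v,j)$, we have $d(v,h(u))\le C$ and $A_i$ is quasi-isometric to $B_j$.
\end{theorem}

Taking $m=n=1$ gives a converse to Dyubina's observation: for non-elementary hyperbolic $A$ and $B$, the wreath products are quasi-isometric exactly when $A$ is quasi-isometric to $B$ and $H$ is bilipschitz equivalent to $K$.

\head{Remark:} Non-amenability cannot be dropped from Theorem~\ref{thm:main}. If $\Sigma$ is the fundamental group of a closed hyperbolic surface, Theorem~\ref{thm:hyp} shows that $(F_2\times\Sigma)\wr\Z$ and $(F_2^2\times\Sigma)\wr\Z$ are not quasi-isometric. For general lamp groups over amenable bases we prove only that (i) and (ii) are necessary. Finite asymptotic dimension enters only through Proposition~\ref{prop:drift}, and the ``if'' parts of all three theorems hold without it.

\section{The two main steps and the results we quote}\label{sec:steps}

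A point $x\in A\wr H$ consists of a finitely supported function $u\mapsto x_u$ from $H$ to $A$, the \emph{lamps}, and a point $c(x)\in H$, the \emph{cursor}. We call the points of the base \emph{sites}.

\head{Standing assumptions:} In this section and in \S\ref{sec:base} and \S\ref{sec:lamps}, the groups $A,B,H,K$ are infinite, $H$ and $K$ have finite asymptotic dimension, and
\[
\Phi:X=A\wr H\to Y=B\wr K
\]
is a quasi-isometry with quasi-inverse $\Psi$.

\medskip
Most of the paper is devoted to the following two statements.

\begin{theorem}\label{thm:base}
There are mutually quasi-inverse quasi-isometries $h:H\to K$ and $\bar h:K\to H$ such that the distances $d(c(\Phi x),h(c(x)))$ and $d(c(\Psi y),\bar h(c(y)))$ are bounded.
\end{theorem}

\begin{theorem}\label{thm:factor}
The group $A$ is a factor of a power of $B$.
\end{theorem}

Theorems \ref{thm:main}, \ref{thm:carnot} and \ref{thm:hyp} are deduced in \S\ref{sec:end}. Besides Hall's marriage theorem, we use five known results. A metric space has \emph{bounded geometry} if it is uniformly discrete and balls of any fixed radius have bounded cardinality.

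\begin{itemize}
\item Gale \cite{Ga}. If $\{0,\dots,m\}^k$ is colored with $k$ colors, then two opposite faces are joined by a monochromatic sequence whose steps have $\ell^\infty$-norm at most $1$.
\item Whyte \cite{Wh}. A quasi-isometry between non-amenable spaces of bounded geometry is at bounded distance from a bilipschitz bijection.
\item Seward \cite{Se}. Every infinite group admits a free action of $\Z$ in which the generator moves all points a bounded distance.
\item Pansu \cite{Pa}. A bilipschitz self-homeomorphism of a Carnot group, with its Carnot--Carath\'eodory metric, is Pansu differentiable almost everywhere, and its differentials are automorphisms.
\item Kapovich, Kleiner and Leeb \cite{KKL}. A quasi-isometry between finite products of non-elementary hyperbolic groups is, up to a permutation of the factors, at bounded distance from a product of quasi-isometries.
\end{itemize}

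\head{Remarks on the proof:} For Theorem~\ref{thm:base} we control the cursor first with sublinear and then with bounded error, as is done for the height function in \cite{EFW1,EFW2}. The sublinear estimate is a coarse differentiation argument in the sense of those papers. If changing a lamp could move the image cursor at a positive speed, then along paths of nearly maximal speed the cursor would almost never pause. But lamps commute, so such paths come in high-dimensional parallel families, and the dimension of $K$ forces pauses in these families at all times.

Once the base is under control, $\Phi$ acts on the lamps like a reversible cellular automaton with bounded errors. We read off a product decomposition from this, in analogy with the block decompositions of Kari \cite{Ka}. The decomposition is only a quasi-isometry. To make it bilipschitz we compare volumes at many distant sites at once. The construction of quasi-isometries in \S\ref{sec:end} extends the one given for finite lamp groups in \cite{GT}.

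\head{Recommendation to the reader:} A reader interested only in non-amenable lamp groups can skip \S\ref{sub:round} and \S\ref{sub:volume}.

\section{Geometric preliminaries}

We write $N_r(E)$ for the closed $r$-neighborhood of a set or a point. A \emph{path} in a graph is a sequence in which consecutive points are equal or adjacent.

\subsection{Lamps and cursors}

Two points of $A\wr H$ are adjacent if they have the same lamps and adjacent cursors, or if they have the same cursor $u$ and differ only in that the lamp at $u$ is multiplied on the right by a generator. Multiplying the lamps on the left by a fixed finitely supported function is an isometry. The following facts are immediate.

\begin{itemize}
\item[(W1)] We have $d(c(x),c(x'))+\sum_u d(x_u,x'_u)\le d(x,x')$. The lamps of $x$ and $x'$ agree outside $N_{d(x,x')}(c(x))$.
\item[(W2)] If a ball $V$ contains both cursors and the lamps agree outside $V$, then $d(x,x')\le 3|V|+\sum_{u\in V}d(x_u,x'_u)$.
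\item[(W3)] For a set of sites $V$, let $d_V(x,x')$ be the distance between $x$ and $x'$ after all lamps outside $V$ are reset to $1$. This is a pseudometric and $d_V\le d$. It equals $d(x,x')$ if the lamps agree outside $V$. It equals $d(c(x),c(x'))$ if they agree on $V$.
\end{itemize}

\head{Notation.} Given $\Phi$ and $\Psi$, we fix an integer $\lambda\ge1$ such that both maps are $\lambda$-Lipschitz and both compositions are within $\lambda$ of the identity. Then
\begin{equation}\label{eq:lower}
d(x,x')\le\lambda\, d(\Phi x,\Phi x')+2\lambda .
\end{equation}
We put $q(x)=c(\Phi x)$. From (W1) we get:
\begin{itemize}
\item[(W4)] When $x$ moves one step, the lamps of $\Phi x$ change by at most $\lambda$ in total, and only at sites within $\lambda$ of $q(x)$.
\end{itemize}

\subsection{Cubes and asymptotic dimension}

The group $K$ has asymptotic dimension less than $k$ if for every $r$ there are an $R$ and a coloring of $K$ with $k$ colors, such that every monochromatic sequence with steps at most $r$ has diameter at most $R$. Pulling back this coloring and applying Gale's theorem gives:

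\begin{lemma}\label{lem:hex}
Suppose $K$ has asymptotic dimension less than $k$. For every $r$ there is an $R$ with the following property. Let $F:\{0,\dots,m\}^k\to K$ send points at $\ell^\infty$-distance $1$ to points at distance at most $r$. Then two opposite faces of the cube are joined by a sequence with steps of $\ell^\infty$-norm at most $1$ whose image has diameter at most $R$.
\end{lemma}

\subsection{Rounding measures}\label{sub:round}

For measures $\mu,\nu$ on a space of bounded geometry, write $\mu\simeq\nu$ if there is a $C$ such that
\[
\mu(E)\le\nu(N_C(E))\quad\text{and}\quad\nu(E)\le\mu(N_C(E))
\]
for all finite $E$. This is an equivalence relation. It holds if $\nu$ is obtained from $\mu$ by moving mass a bounded distance. It is preserved when both measures are multiplied by the counting measure of another such space.

\begin{lemma}\label{lem:round}
Let $W$ and $A$ be groups, $Z$ a space of bounded geometry, and $\varphi:W\to A\times Z$ a quasi-isometry. Let $\mu$ be the image of the counting measure under $\varphi$. Suppose that $\mu\simeq\nu$, where the mass $\nu(a,z)=w(z)$ does not depend on $a$. Then $A$ is a factor of $W\times B$ for every infinite group $B$.
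\end{lemma}

\head{Proof.} Point masses of $\mu$ are bounded, and balls of some fixed radius have $\mu$-measure at least $1$. So $w$ is bounded, and for some $\varepsilon>0$ the set $\{w\ge\varepsilon\}$ is coarsely dense in $Z$. After moving mass a bounded distance, we may assume that $w$ vanishes outside this set.

Take Seward's action of $\Z$ on $B$ and choose an origin in each orbit. Let $n(b)\in\Z$ be the position of $b$ in its orbit. Put
\[
\tilde Z=\{(z,b,j)\in Z\times B\times\Z:\ n(b)w(z)\le j<(n(b)+1)w(z)\},
\]
and let the distance between distinct points be $1+d(z,z')+d(b,b')$. The projection $\tilde Z\to Z\times B$ has fibers of bounded size and coarsely dense image, so it is a quasi-isometry.

Fix an orbit and a point $z$ with $w(z)>0$. The intervals $[nw(z),(n+1)w(z))$ and the intervals $[j,j+1)$ form two partitions of $\R$. Their overlaps transport the measure which gives mass $w(z)$ to each point of the orbit onto the image of the counting measure of $\tilde Z$. No mass moves more than $1+1/\varepsilon$ steps along the orbit.

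Hence the images in $A\times Z\times B$ of the counting measures of $W\times B$ and of $A\times\tilde Z$ are equivalent, with some constant $C$. Join a point of $W\times B$ to a point of $A\times\tilde Z$ if their images are within $C$. This bipartite graph is locally finite and satisfies Hall's condition on both sides, so it has a perfect matching. The matching is a bijective quasi-isometry between uniformly discrete spaces, and is therefore bilipschitz. \qed

\section{Proof of Theorem \ref{thm:base}}\label{sec:base}

We must bound $d(q(x),q(x'))$ whenever $x$ and $x'$ have the same cursor. We first change only the lamp under the cursor, then allow any change at the cost of a sublinear error, and finally remove the error.

\subsection{The drift is sublinear}

\head{The function $\delta$.} Let $\delta(n)$ be the maximum of $d(q(x),q(x'))$ over all pairs which have a common cursor $u$, differ only in the lamp at $u$, and satisfy $d(x_u,x'_u)\le n$. This function is non-decreasing and subadditive, and $\delta(n)\le\lambda n$. So the limit
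\[
s=\lim_{n\to\infty}\delta(n)/n=\inf_{n\ge1}\delta(n)/n
\]
exists.

\begin{proposition}\label{prop:drift}
We have $s=0$.
\end{proposition}

\head{Proof.} Suppose $s>0$.

\head{Choosing constants.} Let $k$ exceed the asymptotic dimension of $K$. Put
\[
L=\lambda(2k+1),\qquad r=kL,\qquad \gamma=1/(8\lambda^2),
\]
and let $R$ be given by Lemma~\ref{lem:hex}. There is a $J$ such that, for all large $m$, the cube $Q=\{0,\dots,m\}^k$ has a subset $Q_0$ with $|Q_0|\le J$ which comes within $\ell^1$-distance $s\gamma m/(16L)$ of every point of $Q$. Put $\varepsilon=s/(16J)$, and choose $C_\varepsilon$ with
\[
\delta(n)\le(s+\varepsilon)n+C_\varepsilon\quad\text{for all }n\ge0 .
\]
Take $m$ large in terms of all these constants, and then $T$ large in terms of $m$.

\head{A family of parallel paths.} There is a path $x(0),\dots,x(T)$, with constant cursor $u$ and changing only the lamp at $u$, such that $d(q(x(0)),q(x(T)))=\delta(T)\ge sT$. Choose distinct sites $u_1,\dots,u_k\in N_k(u)\setminus\{u\}$ and a geodesic $1=a_0,a_1,\dots,a_m$ in $A$. For $\xi\in Q$, let $x^\xi(t)$ be obtained from $x(t)$ by multiplying the lamp at each $u_i$ on the right by $a_{\xi_i}$. Then
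\[
\|\xi-\xi'\|_1\le d(x^\xi(t),x^{\xi'}(t))\le(2k+1)\|\xi-\xi'\|_1 .
\]
Write $y^\xi(t)=\Phi x^\xi(t)$ and $q^\xi(t)=c(y^\xi(t))$. We have
\begin{align}
d(y^\xi(t),y^{\xi'}(t))&\le L\|\xi-\xi'\|_1,\label{eq:trans}\\
d(q^\xi(t),q^\xi(t'))&\le\delta(|t-t'|),\label{eq:long}\\
d(q^\xi(0),q^\xi(T))&\ge sT-2Lkm.\label{eq:ends}
\end{align}
Call an interval $[t,t']\subset[0,T]$ with integer endpoints a \emph{pause} of $\xi$ if
\[
t'-t\ge\gamma m\quad\text{and}\quad d(q^\xi(t),q^\xi(t'))\le s(t'-t)/4 .
\]

\head{Every time lies in a pause.} Fix an integer $t\in[0,T]$ and apply Lemma~\ref{lem:hex} to the map $\xi\mapsto q^\xi(t)$. Let $\xi,\xi'$ be the ends of the resulting sequence, so that $\|\xi-\xi'\|_1\ge m$. Put $v=q^\xi(t)$ and $V=N_{R+r}(v)$. By \eqref{eq:trans} and (W1), the lamps of $y^\xi(t)$ and $y^{\xi'}(t)$ agree outside $V$. Consider
\[
D(t')=\sum_{w\in V}d\big(y^\xi(t')_w,\,y^{\xi'}(t')_w\big).
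\]
By \eqref{eq:lower} and (W2) we have $m\le\lambda(3|V|+D(t))+2\lambda$. Since $m$ is large, $D(t)\ge m/(2\lambda)$.

By \eqref{eq:ends}, one of $q^\xi(0)$ and $q^\xi(T)$ is more than $Lkm+R+r$ away from $v$. Say it is $q^\xi(T)$; in the other case we run time backwards. Then $D(T)=0$ by \eqref{eq:trans} and (W1).

By (W4), a step of either of the two paths contributes at most $\lambda$ to the change in $D$, and contributes nothing unless the image cursor is within $\lambda$ of $V$. So for some $\zeta\in\{\xi,\xi'\}$ there are at least $m/(4\lambda^2)$ times $t'\ge t$ with $q^\zeta(t')\in N_\lambda(V)$. The last of them satisfies
\[
t'-t\ge\gamma m\quad\text{and}\quad d(q^\zeta(t),q^\zeta(t'))\le2R+r+\lambda .
\]
Replacing $\zeta$ by a nearest point of $Q_0$ increases this distance by at most $s\gamma m/8$. As $m$ is large, $[t,t']$ is a pause of that point of $Q_0$.

\head{Pauses are rare.} Let $\zeta\in Q$ have $n$ disjoint pauses of total length $P$. Then $n\le P/(\gamma m)$, so $nC_\varepsilon\le sP/4$ because $m$ is large. Using \eqref{eq:long} on the complementary intervals, and then \eqref{eq:ends}, we get
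\[
sT-2Lkm\le \frac{sP}4+(s+\varepsilon)(T-P)+(n+1)C_\varepsilon
\le(s+\varepsilon)T-\frac{sP}2+C_\varepsilon .
\]
Thus $P\le(2/s)(\varepsilon T+2Lkm+C_\varepsilon)$.

The union of a finite family of intervals is covered by two subfamilies, each consisting of disjoint intervals. The number of integers in a pause is at most twice its length. So the pauses of all points of $Q_0$ together contain at most
\[
\frac{8J}{s}\,(\varepsilon T+2Lkm+C_\varepsilon)=\frac T2+\frac{8J}s(2Lkm+C_\varepsilon)
\]
integers. For large $T$ this contradicts the previous step. \qed

\subsection{Probes}

We now locate the image cursor by making a large change to the lamp at $u$ and seeing where the image lamps change. With $u$ fixed, write $z^a$ for the point $z$ with its lamp at $u$ replaced by $a$. Put
\[
\eta(n)=\delta(4\lambda n)+\lambda .
\]
Then $\eta(n)=o(n)$ by Proposition~\ref{prop:drift}.

\begin{lemma}[Probe Lemma]\label{lem:probe}
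The following holds for all large $n$. Let $x,x'$ have cursor $u$ and satisfy $x_u=x'_u$. Let $a\in A$ be at distance $4\lambda n$ from $x_u$, and let $V=N_{\eta(n)}(q(x))$. If
\[
d_V(\Phi x,\Phi x')\le n\quad\text{and}\quad d_V(\Phi x^a,\Phi x'^a)\le n,
\]
then $d(q(x),q(x'))\le2\eta(n)$.
\end{lemma}

\head{Proof.} Move the lamp at $u$ along a geodesic from $x_u$ to $a$. By the definition of $\delta$ and (W4), the lamps of $\Phi x$ and $\Phi x^a$ agree outside $V$. Likewise those of $\Phi x'$ and $\Phi x'^a$ agree outside $N_{\eta(n)}(q(x'))$.

If the conclusion fails, this last ball misses $V$. Then (W3) gives $d_V(\Phi x',\Phi x'^a)\le\delta(4\lambda n)$, and
\[
d(\Phi x,\Phi x^a)=d_V(\Phi x,\Phi x^a)\le2n+\delta(4\lambda n).
\]
Since $d(x,x^a)=4\lambda n$, \eqref{eq:lower} gives $2n\le\delta(4\lambda n)+2$. This is false for large $n$. \qed

\medskip
Let $e(n)$ be the maximum of $d(q(x),q(x'))$ over pairs with $c(x)=c(x')$ and $d(x,x')\le n$.

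\begin{corollary}\label{cor:sub}
{\rm(i)} We have $e(n)=o(n)$.

{\rm(ii)} There is a $\rho_0$ such that, if $x,x'$ have the same lamps and $d(c(x),c(x'))=n\ge\rho_0$, then $d(q(x),q(x'))\ge n/(2\lambda)$.
\end{corollary}

\head{Proof.} (i) Let $u$ be the common cursor. Replacing $x'_u$ by $x_u$ moves $q(x')$ by at most $\delta(n)$ and does not increase $d(x,x')$. After this replacement $d(x^a,x'^a)=d(x,x')\le n$ for every $a$. Lemma~\ref{lem:probe}, with $\lambda n$ in place of $n$, gives $e(n)\le\delta(n)+2\eta(\lambda n)$ for large $n$.

(ii) The standing assumptions are symmetric, so the analogous function $\bar e$ for $\Psi$ is also $o(n)$. Put $\Delta=d(q(x),q(x'))\le\lambda n$. Let $y$ be the point $\Phi x'$ with its cursor moved to $q(x)$. Then $d(y,\Phi x')=\Delta$ and $d(y,\Phi x)\le2\lambda n$. Applying $\Psi$ and comparing cursors gives $n\le\bar e(2\lambda n)+\lambda\Delta+2\lambda$. \qed

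\subsection{Changing distant lamps}

A \emph{$\rho$-sector} at $u$ is a connected component of the subgraph of $H$ spanned by the sites at distance at least $\rho$ from $u$. Here $\rho$ is a positive integer. Each sector contains a site at distance exactly $\rho$, so there are at most $|N_\rho(u)|$ sectors. A \emph{switch} at a site multiplies the lamp there on the right by a generator, leaving the other lamps and the cursor unchanged. Put $\kappa(\rho)=2\eta(5\lambda\rho)$, so that $\kappa(\rho)=o(\rho)$.

\begin{lemma}\label{lem:boot}
The following holds for all large $\rho$. Let $x^{(0)},\dots,x^{(l)}$ have cursor $u$, each being obtained from the previous one by a switch in a fixed $\rho$-sector $\Omega$ at $u$. If $d(q(x^{(0)}),q(x^{(i)}))\le\rho/(8\lambda)$ for all $i$, then $d(q(x^{(0)}),q(x^{(l)}))\le\kappa(\rho)$.
\end{lemma}

\head{Proof.} Write $x=x^{(0)}$, $x'=x^{(l)}$ and $n=5\lambda\rho$. Take $a$ and $V$ as in Lemma~\ref{lem:probe}. We assume that $\rho\ge\rho_0$ and
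\begin{equation}\label{eq:rho}
2\eta(n)+\lambda<\frac{3\rho}{8\lambda}.
\end{equation}
Join $x$ to $x'$ by a path in three parts. In the first, the cursor goes from $u$ to $\Omega$ in $\rho$ steps. In the second, it stays in $\Omega$, performs the switches in order, and returns to where it entered. In the third, it goes back to $u$ in $\rho$ steps. Replacing each point $z$ by $z^a$ gives a path from $x^a$ to $x'^a$.

A point $z$ of the second part has the same lamps as some $x^{(i)}$. By Corollary~\ref{cor:sub}(ii),
\[
d(q(z),q(x^{(i)}))\ge\frac{\rho}{2\lambda}\quad\text{and}\quad d(q(z^a),q((x^{(i)})^a))\ge\frac{\rho}{2\lambda}.
\]
Also $d(q(x^{(i)}),q((x^{(i)})^a))\le\eta(n)$. Hence both $q(z)$ and $q(z^a)$ are at least $3\rho/(8\lambda)-\eta(n)$ away from $q(x)$. By \eqref{eq:rho} they are more than $\lambda$ away from $V$. By (W4), the image lamps in $V$ do not change during the second part of either path.

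By (W3), the images of the two ends of the second part are therefore at $d_V$-distance equal to the distance between their cursors. For either path this is at most
\[
2\lambda\rho+\frac{\rho}{8\lambda}+2\eta(n)\le 2\lambda\rho+\frac\rho2 .
\]
The first and third parts contribute at most $\lambda\rho$ each. So both $d_V$-distances in Lemma~\ref{lem:probe} are at most $5\lambda\rho=n$, and that lemma applies. \qed

\begin{lemma}\label{lem:switch}
There is a $C_1$ such that $d(q(x),q(x'))\le C_1$ whenever $x'$ is obtained from $x$ by a single switch, at any site.
\end{lemma}

\head{Proof.} Put $\Delta=d(q(x),q(x'))$, which we may assume large, and $\rho=8\lambda\Delta$. If the site is less than $\rho$ from the cursor, then $d(x,x')\le2\rho$, so $\Delta\le e(16\lambda\Delta)$. Otherwise Lemma~\ref{lem:boot} gives $\Delta\le\kappa(8\lambda\Delta)$. Both $e$ and $\kappa$ are sublinear, so $\Delta$ is bounded. \qed

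\subsection{Completing the proof of Theorem \ref{thm:base}}

Fix a $\rho$ for which Lemma~\ref{lem:boot} holds and $\kappa(\rho)+C_1\le\rho/(8\lambda)$. Consider any sequence of switches in a single $\rho$-sector at the cursor. We claim that $q$ stays within $\kappa(\rho)$ of its initial value. Indeed, if this holds up to some stage, then by Lemma~\ref{lem:switch} the next value is within $\rho/(8\lambda)$ of the initial one, and Lemma~\ref{lem:boot} improves this to $\kappa(\rho)$.

Treating the sectors one at a time, we conclude that
\begin{equation}\label{eq:far}
d(q(x),q(x'))\le C_2:=|N_\rho(1)|\,\kappa(\rho)
\end{equation}
whenever $x$ and $x'$ have the same cursor $u$ and the same lamps on $N_\rho(u)$.

Now let $x,x'$ be arbitrary points with cursor $u$. Let $x''$ have cursor $u$, the lamps of $x$ on $N_\rho(u)$, and those of $x'$ elsewhere. Then \eqref{eq:far} applies to $x$ and $x''$. It also applies to $x''$ and $x'$ once both cursors are moved to a site at distance $2\rho+1$ from $u$. Hence
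\[
d(q(x),q(x'))\le2C_2+2\lambda(2\rho+1).
\]
Let $h(u)$ be the value of $q$ at the point with trivial lamps and cursor $u$. Then $h$ is Lipschitz and $q(x)$ is within bounded distance of $h(c(x))$. The same argument for $\Psi$ gives $\bar h$. Since $\Phi$ and $\Psi$ are quasi-inverse, so are $h$ and $\bar h$. \qed

\section{Proof of Theorem \ref{thm:factor}}\label{sec:lamps}

\head{Notation.} We write $a\approx a'$ if $d(a,a')$ is bounded by a constant depending only on the groups and on $\Phi$ and $\Psi$. For points of $X$ or $Y$, the symbol $\approx$ means that this holds for the lamps at every site, with no condition on the cursors.

\subsection{Locality and splittings}\label{sub:split}

\begin{lemma}\label{lem:local}
There are $r$ and $C$ such that, for all $x,x'\in X$ and $v\in K$,
\[
d\big((\Phi x)_v,(\Phi x')_v\big)\le C+C\sum_{u\in N_r(\bar h(v))}d(x_u,x'_u).
\]
The same holds for $\Psi$, with $h$ in place of $\bar h$. In particular, $\Phi$ and $\Psi$ preserve the relation $\approx$.
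\end{lemma}

\head{Proof.} By Theorem~\ref{thm:base} and (W4), we can choose $r$ so that a step in $X$ changes the image lamp at $v$ only if it starts with the cursor in $U=N_r(\bar h(v))$. Each such step changes it by at most $\lambda$.

Join $x$ to $x'$ as follows. Move the cursor to $\bar h(v)$ along a geodesic and adjust the lamps in $U$. Visit each component of $H\setminus U$ once, and adjust its lamps without leaving it. Finally go from $\bar h(v)$ to $c(x')$ along a geodesic. There are at most $|N_{r+1}(1)|$ components. So the number of steps starting in $U$ exceeds $\sum_{u\in U}d(x_u,x'_u)$ by a bounded amount. \qed

\begin{definition}
A \emph{splitting} of a group $W$ along a group $A_0$ is a pair of Lipschitz maps $\pi:W\to A_0$ and $\tau:A_0\times W\to W$ satisfying, with bounded error,
\begin{equation}\label{eq:split}
\pi(\tau(a,g))\approx a,\qquad \tau(\pi(g),g)\approx g,\qquad \tau(a,\tau(a',g))\approx\tau(a,g).
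\end{equation}
\end{definition}

Given a splitting, let $Z=\tau(1,W)\subset W$. The identities \eqref{eq:split} show that
\begin{equation}\label{eq:phi}
\varphi:W\to A_0\times Z,\qquad\varphi(g)=(\pi(g),\tau(1,g)),
\end{equation}
is a quasi-isometry, with quasi-inverse the restriction of $\tau$.

\head{The sets $S_u$.} For $u\in H$ let $S'_u=\{v\in K: u\in N_r(\bar h(v))\}$. Choose $R$ so that, for every $u$, the ball $S_u=N_R(h(u))$ contains $S'_u$, contains $N_r(h(u))$, and contains $N_r(h(u'))$ for all $u'\in N_r(\bar h(v))$ with $v\in S'_u$. For $g\in B^{S_u}$, let $\hat g\in Y$ have cursor $h(u)$, lamps $g$ on $S_u$, and trivial lamps elsewhere.

Fix a decomposition $A=A_0\times A'$, where $A'$ may be trivial. Write $x[u,a]$ for the point $x$ with the $A_0$-coordinate of its lamp at $u$ replaced by $a$. Let $\pi_u(g)$ be the $A_0$-coordinate of $(\Psi\hat g)_u$. Let $\tau_u(a,g)$ be the restriction to $S_u$ of the lamps of $\Phi\big((\Psi\hat g)[u,a]\big)$.

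\begin{lemma}\label{lem:split}
The pair $(\pi_u,\tau_u)$ is a splitting of $B^{S_u}$ along $A_0$, with constants independent of $u$.
\end{lemma}

\head{Proof.} Both maps are uniformly Lipschitz by Lemma~\ref{lem:local}, since distinct points are at distance at least $1$. Put $x=\Psi\hat g$. Then $x[u,\pi_u(g)]=x$ and $\Phi x\approx\hat g$, which gives the second identity.

Now put $x'=x[u,a']$ and $g'=\tau_u(a',g)$. For $v\notin S_u$, Lemma~\ref{lem:local} gives $(\Phi x')_v\approx(\Phi x)_v\approx1$. So $\Phi x'\approx\hat g'$, and therefore $\Psi\hat g'\approx x'$. Reading the lamp at $u$ gives the first identity. We also get $(\Psi\hat g')[u,a]\approx x[u,a]$, and applying $\Phi$ gives the third. \qed

\subsection{A volume estimate}\label{sub:volume}

In this subsection $A_0=A$. A splitting defines maps
\[
T_a(g)=\tau(a\pi(g),g),\qquad a\in A,
\]
which translate the $A$-coordinate. We write $T^u_a$ for those defined by $(\pi_u,\tau_u)$. At a given site they may distort volume. The point of the next lemma is that distortions at distant sites multiply, while their product is controlled by a single quasi-isometry.

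\begin{lemma}\label{lem:volume}
Suppose $B$ is amenable. There is a $C$ with the following property. For every $\varepsilon>0$, all but finitely many $u\in H$ satisfy
\[
|\Omega|\le(1+\varepsilon)\,|N_C(T^u_a\Omega)|
\]
for all $a\in A$ and all finite $\Omega\subset B^{S_u}$.
\end{lemma}

\head{Proof.} Let $u_1,\dots,u_n$ be sites whose balls $S_i=S_{u_i}$ are pairwise disjoint, and let $a_1,\dots,a_n\in A$. Let $\sigma$ be the isometry of $X$ which multiplies the lamp at each $u_i$ on the left by $a_i$. Put $\Theta=\Phi\sigma\Psi$. This quasi-isometry of $Y$ has fibers of bounded size. By Theorem~\ref{thm:base} it moves cursors a bounded distance. Neither bound depends on $n$, on the $u_i$ or on the $a_i$.

We claim that, with errors which are also independent of these choices,
\begin{equation}\label{eq:theta}
(\Theta y)|_{S_i}\approx T^{u_i}_{a_i}(y|_{S_i}),\qquad (\Theta y)_v\approx y_v\ \text{ for }v\notin\textstyle\bigcup_i S_i .
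\end{equation}
If $v$ lies in no $S'_{u_i}$, then $\sigma$ does not affect the lamps in $N_r(\bar h(v))$, so $(\Theta y)_v\approx y_v$ by Lemma~\ref{lem:local}. If such a $v$ lies in $S_i$, then $T^{u_i}_{a_i}(y|_{S_i})_v\approx y_v$ for the same reason. Finally let $v\in S'_{u_i}$, and put $g=y|_{S_i}$. By the choice of $R$, the lamps of $\Psi y$ and $\Psi\hat g$ are within bounded distance on $N_r(\bar h(v))$. This ball contains no $u_j$ with $j\ne i$. So the same is true of $\sigma\Psi y$ and $(\Psi\hat g)[u_i,a_i\pi_{u_i}(g)]$. Another application of Lemma~\ref{lem:local} proves the claim. Let $C$ bound the errors in \eqref{eq:theta}.

There is a finite set $\Lambda\supset\bigcup_iS_i$ such that, whenever $c(y)=1$, the lamps of $y$ and $\Theta y$ agree outside $\Lambda$. Indeed, $\Psi y$ is joined to $\sigma\Psi y$ by a path whose cursor stays in a finite set independent of $y$, and we apply Theorem~\ref{thm:base} and (W4). Put $\Lambda'=\Lambda\setminus\bigcup_iS_i$.

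Let $\Omega_i\subset B^{S_i}$ and $F\subset B$ be finite. Consider the points $y$ with cursor $1$, with $y|_{S_i}\in\Omega_i$ for each $i$, with $y_v\in F$ for $v\in\Lambda'$, and with trivial lamps outside $\Lambda$. Counting these points and their images under $\Theta$ gives
\[
|F|^{|\Lambda'|}\prod_i|\Omega_i|\le M\,|N_C(F)|^{|\Lambda'|}\prod_i|N_C(T^{u_i}_{a_i}\Omega_i)|,
\]
where $M$ depends only on $\Phi$ and $\Psi$. Letting $F$ run through a F\o lner sequence, we obtain
\[
\prod_i|\Omega_i|\le M\prod_i|N_C(T^{u_i}_{a_i}\Omega_i)| .
\]
If infinitely many sites violated the lemma, we could choose $n$ of them with disjoint balls, and we would get $(1+\varepsilon)^n\le M$ for every $n$. \qed

\begin{corollary}\label{cor:volume}
Suppose $B$ is amenable, and let $W=B^{N_R(1)}$. Then $W$ has a splitting along $A$ such that $|\Omega|\le|N_C(T_a\Omega)|$ for all $a\in A$ and all finite $\Omega\subset W$.
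\end{corollary}

\head{Proof.} For each $n$ choose a site satisfying Lemma~\ref{lem:volume} with $\varepsilon=1/n$. Identify its ball with $N_R(1)$ by translation, to get a splitting $(\pi_n,\tau_n)$ of $W$. Put $b=\pi_n(1)$ and replace these maps by $b^{-1}\pi_n(g)$ and $\tau_n(ba,g)$. This only permutes the maps $T_a$. Now $\pi_n(1)=1$ and $\tau_n(1,1)\approx1$. The maps are uniformly Lipschitz and the groups are locally finite as metric spaces, so a subsequence converges pointwise. The limit has the required properties. \qed

\subsection{Completing the proof of Theorem \ref{thm:factor}}

Take $A_0=A$. If $B$ is non-amenable, apply Whyte's theorem to the quasi-isometry \eqref{eq:phi} given by any one of the splittings in Lemma~\ref{lem:split}. It shows that $A$ is a factor of $B^{S_u}$.

Suppose $B$ is amenable. Take the splitting of Corollary~\ref{cor:volume} and the resulting quasi-isometry $\varphi:W\to A\times Z$. Then $A$ is amenable too, since otherwise $A\times Z$ would satisfy a linear isoperimetric inequality, slice by slice, and so would $W$.

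Let $A$ act on $A\times Z$ by left translation in the first coordinate. By \eqref{eq:split} we have $\varphi(T_ag)\approx a\varphi(g)$. Let $\mu$ be the image of the counting measure under $\varphi$. Applying Corollary~\ref{cor:volume} to $\Omega=\varphi^{-1}(E)$, we find a $C'$ such that $\mu(E)\le\mu(aN_{C'}(E))$ for all $a$ and all finite $E$. Using this also for $a^{-1}$ and $aE$, we have
\begin{equation}\label{eq:hall}
\mu(E)\le\mu(aN_{C'}(E))\quad\text{and}\quad\mu(aE)\le\mu(N_{C'}(E)).
\end{equation}
Fix a right-invariant mean on $A$, and let $w(z)$ be the mean of the bounded function $a\mapsto\mu(a,z)$. Put $\nu(a,z)=w(z)$. For finite $E$, the mean of $a\mapsto\mu(aE)$ is $\nu(E)$. So averaging \eqref{eq:hall} over $a$ gives $\mu\simeq\nu$. By Lemma~\ref{lem:round}, $A$ is a factor of $W\times B$, which is a power of $B$. \qed

\section{Proofs of the classification theorems}\label{sec:end}

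\subsection{Proof of Theorem \ref{thm:main}}

Conditions (i) and (ii) are necessary by Theorems \ref{thm:base} and \ref{thm:factor}, the latter applied to both $\Phi$ and $\Psi$. For the converse we use the following construction.

\head{Local bijections.} For a pointed metric space $P$, let $P^{(H)}$ be the set of functions $H\to P$ which equal the base point at all but finitely many sites. Groups are pointed by the identity. Let $h:H\to K$ be a quasi-isometry with quasi-inverse $\bar h$. Call a bijection $G:P^{(H)}\to P'^{(K)}$ \emph{local over $h$} if there is a $C$ with the following property. Whenever $f,f'$ differ only at $u$, the functions $Gf,Gf'$ differ only on $N_C(h(u))$, and
\[
\sum_v d\big((Gf)_v,(Gf')_v\big)\le C\,d(f_u,f'_u);
\]
and the same holds for $G^{-1}$ with $\bar h$ in place of $h$.

If $P=A$ and $P'=B$, then $(f,p)\mapsto(Gf,h(p))$ is a quasi-isometry from $A\wr H$ to $B\wr K$. Indeed, this map and $(g,v)\mapsto(G^{-1}g,\bar h(v))$ are Lipschitz by (W2), and they are quasi-inverse.

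\head{Sufficiency of (i) and (ii).} By Whyte's theorem there is a bilipschitz bijection $H\to K$. It induces a local bijection $B^{(H)}\to B^{(K)}$, so we may assume $K=H$.

Write $P\equiv P'$ if there is a bijection $P^{(H)}\to P'^{(H)}$ which is local over the identity. This is an equivalence relation, it is compatible with direct products, and it holds for spaces related by a pointed bilipschitz equivalence. By Whyte's theorem the projection $H\times\{1,\dots,l\}\to H$ is at bounded distance from a bijection. Rearranging coordinates by this bijection shows that $P\equiv P^l$ for every $P$ and every $l\ge1$.

Let $A^n$ be bilipschitz equivalent to $B\times Z$. After translating $B$ and choosing the base point of $Z$ suitably, the equivalence is pointed. Then
\[
A\equiv A^n\equiv B\times Z\equiv B\times B\times Z\equiv B\times A .
\]
By symmetry $B\equiv A\times B$. Hence $A\equiv B$. \qed

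\subsection{Proof of Theorem \ref{thm:carnot}}

Suppose the wreath products are quasi-isometric. The bases are quasi-isometric by Theorem~\ref{thm:base}. By Lemma~\ref{lem:split}, some $B^n$ has a splitting along $A$. Put $G=G_B^n$ and pass to asymptotic cones. We get Lipschitz maps $\pi:G\to G_A$ and $\tau:G_A\times G\to G$, for the Carnot--Carath\'eodory metrics, which satisfy \eqref{eq:split} exactly. Then
\[
(a,g)\mapsto(\pi(g),\tau(a,g))
\]
is a Lipschitz involution of $G_A\times G$, so it is bilipschitz. Let $D$ be its Pansu differential at a point where this exists and is an automorphism. The first coordinate of $D(a,g)$ has the form $p(g)$ for a homomorphism $p:G\to G_A$. So $D$ maps $G_A\times\ker p$ isomorphically onto $\{1\}\times G$. Thus $G_A$ is a direct factor of $G_B^n$. The other condition follows by symmetry.

Conversely, suppose $G_B^n=G_A\times G'$. Give $G_A$ and $G'$ left-invariant Riemannian metrics. Let $Z$ be a maximal $1$-separated subset of $G'$, and partition $G'$ into Borel sets $E_z$ of uniformly bounded diameter with $z\in E_z$. Let $F\subset G_A$ and $F'\subset G_B^n$ be bounded fundamental domains for $A$ and $B^n$. Send each $g\in B^n$ to the pair $(a,z)$ for which $g\in aF\times E_z$. This is a quasi-isometry $B^n\to A\times Z$.

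The overlaps of the tiles $gF'$ with the tiles $aF\times E_z$ show that the hypothesis of Lemma~\ref{lem:round} holds, with
\[
w(z)=\operatorname{vol}(F)\operatorname{vol}(E_z)/\operatorname{vol}(F').
\]
So $A$ is a factor of $B^{n+1}$. By symmetry $B$ is a factor of a power of $A$, and Theorem~\ref{thm:main} applies. \qed

\subsection{Proof of Theorem \ref{thm:hyp}}

For two non-negative functions, we write $\asymp$ if each is bounded by an affine function of the other.

\begin{lemma}\label{lem:hyp}
Let $W=\prod_\alpha W_\alpha$ be a finite product of non-elementary hyperbolic groups. Let $(\pi,\tau)$ be a splitting of $W$ along a non-elementary hyperbolic group $A_0$. Then there is an index $\alpha$ with
\[
d(\pi(g),\pi(g'))\asymp d(g_\alpha,g'_\alpha),
\]
and $A_0$ is quasi-isometric to $W_\alpha$.
\end{lemma}

\head{Proof.} By \eqref{eq:split}, the Lipschitz map
\[
(g,g')\mapsto\big(\tau(\pi(g'),g),\,\tau(\pi(g),g')\big)
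\]
has its square at bounded distance from the identity. So it is a quasi-isometry of $W\times W$. By \cite{KKL}, each coordinate of $\tau(\pi(g'),g)$ is, up to bounded error, a function of a single coordinate of $(g,g')$.

Setting $g=g'$, and using that every $W_\alpha$ is unbounded, we see that the coordinate with index $\alpha$ is either always near $g_\alpha$ or always near $g'_\alpha$. Let $I$ be the set of indices of the second kind. Then
\[
\sum_{\alpha\in I}d(g_\alpha,g'_\alpha)\asymp d\big(\tau(\pi(g'),g),g\big)\asymp d(\pi(g),\pi(g')),
\]
where the second relation follows from \eqref{eq:split}. Since $\pi$ is coarsely onto, $A_0$ is quasi-isometric to $\prod_{\alpha\in I}W_\alpha$. As $A_0$ is unbounded and contains no quasi-isometrically embedded $\Z^2$, we have $|I|=1$. \qed

\medskip
Suppose the wreath products are quasi-isometric. Write $x_{u,i}\in A_i$ and $y_{v,j}\in B_j$ for the coordinates of the lamps. Apply Lemmas \ref{lem:split} and \ref{lem:hyp} at the site $u$ with $A_0=A_i$. We obtain an index $\theta(u,i)=(v,j)$ such that $v\in S_u$ and $B_j$ is quasi-isometric to $A_i$. By Lemma~\ref{lem:local} we have $(\Psi y)_{u,i}\approx\pi_u(y|_{S_u})$. Hence, as functions of $y,y'\in Y$,
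\[
d\big((\Psi y)_{u,i},(\Psi y')_{u,i}\big)\asymp d\big(y_{\theta(u,i)},y'_{\theta(u,i)}\big).
\]
Exchanging the roles of $\Phi$ and $\Psi$ gives a map $\bar\theta$ in the other direction. Since $\Psi\Phi x\approx x$,
\[
d(x_{u,i},x'_{u,i})\asymp d\big(x_{\bar\theta\theta(u,i)},x'_{\bar\theta\theta(u,i)}\big)
\]
as functions of $x,x'\in X$. The coordinates are independent and unbounded, so $\bar\theta\theta$ is the identity. Likewise $\theta\bar\theta$ is the identity, and $\theta$ is the required bijection.

Conversely, suppose $h$ and $\theta$ are given. For each of the finitely many quasi-isometric pairs $A_i,B_j$, Whyte's theorem provides a bilipschitz bijection $A_i\to B_j$, which we may take to preserve the identity. Using these bijections, carry the coordinate $(u,i)$ to the coordinate $\theta(u,i)$. This defines a bijection $A^{(H)}\to B^{(K)}$ which is local over $h$. So the wreath products are quasi-isometric. \qed

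\end{document}
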